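\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Levi}{\mathscr{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{CR measures and the F.\ and M.\ Riesz Theorem on abstract CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the F.\ and M.\ Riesz Theorem holds on minimal CR manifolds that are not assumed to be locally embeddable. In CR codimension one, every CR measure is absolutely continuous on every open orbit, with no condition on the Levi form or on the type. The proof shows that the points where a measure oscillates at two opposite frequencies form a pseudoconcave set, and it treats the remaining points by a weak-type estimate. In every CR dimension and every CR codimension at least two, we construct an everywhere minimal manifold that carries a singular CR measure.
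\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorem of F.\ and M.\ Riesz~\cite{Riesz} says that a measure on the circle is absolutely continuous if it is the boundary value of a holomorphic function. Its counterpart in several variables concerns measures that solve the tangential Cauchy--Riemann equations, and it needs a geometric hypothesis: on $\CC^n\times\RR$, the Dirac mass in the last variable is a solution. For CR submanifolds of $\CC^N$, minimality is enough. Indeed, the extension theorems of Tr\'epreau~\cite{Trepreau} and Tumanov~\cite{Tumanov} exclude pairs of opposite covectors from the wave front set of a solution, and then the microlocal theorem of Brummelhuis~\cite{Brummelhuis} gives absolute continuity. Berhanu and Hounie developed the theory for planar vector fields~\cite{BH01,BH03} and for locally integrable systems~\cite{BH05}; see~\cite{BCH} for background.

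It is natural to ask whether minimality is still enough for \emph{abstract} CR manifolds, which in general have no local embedding~\cite{Nirenberg,JT}. Recall that a CR structure of type $(n,d)$ on a smooth manifold $M$ of dimension $2n+d$ is a smooth involutive subbundle $\V\subset\CC TM$ of rank $n\ge1$ with $\V\cap\overline\V=0$. The integer $d$ is the \emph{CR codimension}, and we write $H:=\Re(\V\oplus\overline\V)$. A \emph{CR measure} is a distribution of order zero that is annihilated by all sections of $\V$. The \emph{orbit} of a point is the set that can be reached from it along piecewise smooth curves tangent to $H$. The manifold is \emph{minimal} at $p$ if, in every open neighborhood of $p$, the orbit of $p$ is open. Our first main result answers the question in codimension one.

\begin{theorem}[F.\ and M.\ Riesz Theorem in hypersurface type]\label{thm:main}
Let $M$ be a smooth CR manifold of type $(n,1)$ and let $\mu$ be a CR measure on $M$. Then $\mu$ is absolutely continuous on every open orbit. Equivalently, the singular part of $\mu$ is concentrated on the orbits that are complex hypersurfaces.
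\end{theorem}

To our knowledge, the conclusion was previously available in two situations. One is that of locally integrable structures, recalled above. The other is that of points where a condition on the brackets makes the wave front set one-sided, so that~\cite{Brummelhuis} applies; the basic case is a nonzero Levi form, see~\cite{BX}. Theorem~\ref{thm:main} allows the Levi form to change sign and to vanish to infinite order on an arbitrary set.

Our second main result shows that the restriction on the codimension cannot be removed.

\begin{theorem}\label{thm:example}
Let $n\ge1$ and $d\ge2$. There is a smooth CR structure of type $(n,d)$ on $S^3\times\RR^{d-1}\times\CC^{n-1}$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item It is minimal at every point, and $H$ is bracket-generating on a dense open set.
\item It admits a nonzero CR measure supported in a smooth real hypersurface.
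\end{enumerate}
\end{theorem}

\begin{corollary}
Let $n,d\ge1$. All CR measures on all everywhere minimal smooth CR manifolds of type $(n,d)$ are absolutely continuous if and only if $d=1$.
\end{corollary}

The main obstacle in Theorem~\ref{thm:main} is that there are no first integrals, so that neither the Baouendi--Treves approximation theorem~\cite{BT} nor attached analytic discs are available. We therefore do not try to show that the wave front set is one-sided. We thicken $M$ by one real variable and split $\mu$ into two almost holomorphic functions, one on each side of $M$. A point is called \emph{resonant} if, near it, both functions have non-negligible Taylor coefficients at the same place and at comparable frequencies. The order of these coefficients is taken proportional to the logarithm of the frequency. This choice turns a displacement by a fixed fraction of the scale into a polynomial gain, which errors of infinite order cannot spoil. We prove that the closure of the set of resonant points is pseudoconcave (Proposition~\ref{prop:concave}). By a theorem of Bony~\cite{Bony}, it then avoids the open orbits. Two known ideas enter here. Logarithmic weights reveal the superharmonicity of microlocal regularity, as in Duistermaat and H\"ormander~\cite{DH}, and the minimum of two plurisubharmonic functions retains a maximum principle along complex curves, as in S{\l}odkowski~\cite{Slodkowski}.

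Away from resonant points, one of two opposite frequencies is negligible at each location and scale, but which one may depend on both. We show that this is sufficient for absolute continuity (Theorem~\ref{thm:line}). For this we use the technique of De Philippis and Rindler~\cite{DPR}: one freezes the polar of the measure, solves for the measure in terms of a small error, and combines a weak $(1,1)$ estimate with positivity. In our case the singular integral that solves for the measure is built from the measure itself. The role of opposite frequencies goes back to Uchiyama~\cite{Uchiyama} and~\cite{Brummelhuis}.

\begin{remark}
Theorem~\ref{thm:example} rests on a bounded solution with nowhere dense support of a perturbed Lewy equation. We glue high-frequency solutions by the method of Cohen (see~\cite[\S13.6]{HormanderII}), which Rosay~\cite{Rosay} used to obtain CR functions that vanish on an open set. We need to open a dense family of holes, at a summable cost, without losing the solution. A one-variable precedent is Khrushchev's construction of functions that live on a Cantor set and have a smooth Cauchy transform~\cite{Khrushchev}.
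\end{remark}

\medskip
{\bf Plan of the paper.}
Section~\ref{sec:prelim} recalls facts about orbits and constructs formal holomorphic charts. Section~\ref{sec:cauchy} studies the Cauchy transforms of a CR measure on small discs. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{thm:example} in Section~\ref{sec:example}, which can be read independently. The Appendix contains the proof of the one-dimensional criterion, Theorem~\ref{thm:line}.

\section{Preliminaries on CR manifolds}\label{sec:prelim}

\subsection{Orbits}
By Sussmann's theorem~\cite{Sussmann}, each orbit is an immersed submanifold to which all sections of $H$ are tangent. In particular, an orbit is open if $H$ is bracket-generating at one of its points. In type $(n,1)$, an orbit that is not open is an integral manifold of $H$, that is, a complex hypersurface. By the Frobenius theorem, an open orbit contains a point where the Levi form is nonzero.

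\begin{theorem}[{Bony~\cite[Th\'eor\`eme~2.1]{Bony}}]\label{thm:bony}
Let $\Sigma$ be a relatively closed subset of an open set in $\RR^N$, and let $X$ be a smooth real vector field on that open set. Assume that $X\psi(p)=0$ whenever $p\in\Sigma$ and $\psi$ is a smooth real function with $\psi(p)=0$ and $\psi\le0$ on $\Sigma$ near $p$. Then every integral curve of $X$ that meets $\Sigma$ is contained in $\Sigma$.
\end{theorem}

Until the end of Section~\ref{sec:main}, all structures have type $(n,1)$. Let $\Omega$ be an open box with coordinates $(x,t)=(x',x'',t)\in\RR^n\times\RR^n\times\RR$. A CR structure on $\Omega$ is \emph{adapted} if $\partial_t$ is nowhere in $H$ and $\V$ is spanned by vector fields
\begin{equation}\label{eq:L}
L_j=\partial_{x''_j}+\sum_{i=1}^n b_{ji}(x,t)\,\partial_{x'_i}+a_j(x,t)\,\partial_t,\qquad j=1,\dots,n.
\end{equation}
These vector fields commute, because $\V$ is involutive.

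\begin{lemma}\label{lem:box}
Let $p$ belong to an open orbit of $M$. There is a local diffeomorphism from a box $\Omega\ni0$ into $M$ that sends $0$ to $p$ and pulls $\V$ back to an adapted structure with the following property. A segment in $\Omega$ tangent to $H$ joins $0$ to a point where the Levi form is nonzero.
\end{lemma}

\begin{proof}
Join $p$ to a point with nonzero Levi form by a piecewise smooth curve tangent to $H$. Since $H$ has rank at least two, a small $L^1$ perturbation of the velocity makes it smooth and nowhere zero. The new curve $\gamma$ still ends where the Levi form is nonzero. Along $\gamma$ choose a frame $X_1,\dots,X_n,JX_1,\dots,JX_n,T$ with $X_1=\gamma'$ and $X_j\in H$, where $J$ is the complex structure of $H$. Extend $\gamma$ to a local diffeomorphism of a thin box whose coordinate fields agree with this frame on the first axis. The structure is adapted along the axis, and hence on a thinner box.
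\end{proof}

\subsection{Formal holomorphic charts}\label{subsec:charts}
Fix an adapted structure on $\Omega$ and boxes $\Omega_0\Subset\Omega_1\Subset\Omega$. We add a real variable $y$, write $w=t+iy$ and $\zeta=(x,w)$, and identify $\Omega$ with $\{y=0\}$. Set $\pi(\zeta):=(x,t)$. A function is \emph{flat} at a point if all its derivatives, including that of order zero, vanish there. Each smooth $a(x,t)$ has a smooth extension $\tilde a(x,w)$ such that $\partial_{\bar w}\tilde a$ is flat on $\{y=0\}$. Extending the coefficients in \eqref{eq:L} in this way, we define
\[
\tilde L_j:=\partial_{x''_j}+\sum_i\tilde b_{ji}\,\partial_{x'_i}+\tilde a_j\,\partial_w .
\]
Let $e:=(0,\dots,0,1)\in\CC^{n+1}$.

\begin{lemma}\label{lem:charts}
There are maps $Z_q(\zeta)\in\CC^{n+1}$, jointly smooth in $q=(x_q,t_q)\in\Omega_1$ and in $\zeta$ near $q$, such that
\begin{enumerate}[label=(\alph*)]
\item $\tilde L_jZ_q$ and $\partial_{\bar w}Z_q$ are flat at $q$;
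\item $Z_q(x_q,w)=(w-t_q)e$;
\item the real differential of $Z_q$ at $q$ is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the $L_j$ commute, the equations $L_jZ=0$ have a unique solution in formal power series at $q$ with $Z=(x'-x'_q,t-t_q)$ on $\{x''=x''_q\}$. Its coefficients are smooth in $q$. Replace $t$ by $w$ and apply Borel's lemma with parameters. This gives (a). Subtracting the flat function $Z_q(x_q,w)-(w-t_q)e$ gives (b). The components of $Z_q$ have independent differentials at $q$, and their common kernel is $\V_q\oplus\CC\partial_{\bar w}$. This space contains no nonzero real vector because $\partial_t\notin H$, which proves (c).
\end{proof}

For $\pi(\zeta)\in\overline{\Omega_0}$ and $y(\zeta)$ small, let $E_\zeta$ be the local inverse of $Z_{\pi(\zeta)}-Z_{\pi(\zeta)}(\zeta)$. The maps $E_\zeta$ are defined on a fixed ball of $\CC^{n+1}$, they depend smoothly on $\zeta$, and $E_\zeta(se)=(x,w+s)$ for small $s\in\CC$. Hence there are complex linear forms $\ell_\zeta$, smooth in $\zeta$, with
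\begin{equation}\label{eq:height}
y(E_\zeta(\eta))=y(\zeta)+\Im\ell_\zeta(\eta)+O(|\eta|^2),\qquad \ell_\zeta(e)=1.
\end{equation}
Write $\tilde L_j$ and $\partial_{\bar w}$ in the coordinates $\eta=E_\zeta^{-1}$. By Lemma~\ref{lem:charts}, their $\partial_\eta$-components are flat at $\pi(\zeta)$, and their $\partial_{\bar\eta}$-components form an invertible matrix. Therefore
\begin{equation}\label{eq:dbar}
\partial_{\bar\eta_i}=\sum_j\alpha_{ij}\tilde L_j+\alpha_{i0}\,\partial_{\bar w}+\sum_r\gamma_{ir}\,\partial_{\eta_r},
\qquad\gamma_{ir}\text{ flat at }\pi(\zeta),
\end{equation}
where all coefficients are smooth, uniformly in $\zeta$.

For $p\in\Omega_0$ and a smooth real function $\varphi(\zeta)$, define the Hermitian form
\[
\Levi_p\varphi(\eta):=\sum_{i,r}\frac{\partial^2(\varphi\circ E_p)}{\partial\eta_i\partial\bar\eta_r}(0)\,\eta_i\bar\eta_r .
\]
By Lemma~\ref{lem:charts}(a), the map $Z_p$ carries $\V$ to a bundle that agrees to infinite order at $0$ with the CR structure of the real hypersurface $Z_p(\Omega)=\{y\circ E_p=0\}$. Consequently $dE_p(\ker\ell_p)=H_p$, and the restriction of $\Levi_py$ to $\ker\ell_p$ is a nonzero multiple of the Levi form of $\V$ at $p$.

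\section{Cauchy transforms and small discs}\label{sec:cauchy}

\subsection{The two Cauchy transforms}
Let $\mu$ be a CR measure on $\Omega$. Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ on $\Omega_1$, and set $f:=\chi\mu$. The wave front set of $f$ lies in the annihilator of $H$, and $\partial_t\notin H$. Hence the bounded function $\hat f(\xi,\tau)$ decays rapidly in a cone $\{|\xi|\ge C|\tau|\}$. In particular, $f$ is a smooth function of $x$ with values in distributions in $t$. For $\pm y>0$ we define
\begin{equation}\label{eq:U}
\begin{split}
U^\pm(x,w)&:=\frac{\pm1}{2\pi i}\int\frac{f(x,t')}{t'-w}\,dt'\\
&=\frac1{(2\pi)^{2n+1}}\iint_{\pm\tau>0}e^{i(x\cdot\xi+w\tau)}\hat f(\xi,\tau)\,d\xi\,d\tau .
\end{split}
\end{equation}
These functions are smooth, and holomorphic in $w$. With $N:=4n+4$, the second formula gives
\begin{equation}\label{eq:growth}
|U^\pm|+|\nabla U^\pm|\le C\eps^{-N}\qquad\text{where }\pm y\ge\eps^2,\quad 0<\eps<1.
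\end{equation}

\begin{lemma}\label{lem:smooth}
Near $\overline{\Omega_0}$, each function $\tilde L_jU^\pm$ extends smoothly across $\{y=0\}$.
\end{lemma}

\begin{proof}
The distribution $L_jf$ vanishes on $\Omega_1$, so its Cauchy transform is smooth near $\overline{\Omega_0}$. The difference between $\tilde L_jU^\pm$ and this transform is a sum of terms
\[
c\int\frac{\tilde a(x,w)-a(x,t')}{w-t'}\,Df(x,t')\,dt',
\]
where $a$ is a coefficient of $L_j$ and $D$ is a coordinate derivative. The kernel equals
\[
\int_0^1(\partial_w\tilde a)(x,t'+\sigma(w-t'))\,d\sigma
+\frac{\bar w-t'}{w-t'}\int_0^1(\partial_{\bar w}\tilde a)(x,t'+\sigma(w-t'))\,d\sigma .
\]
The last integral is flat on $\{y=0\}$, and $|w-t'|\ge|y|$. Thus all derivatives of the kernel are bounded. Since $Df$ is smooth in $x$ and compactly supported, all derivatives of $\tilde L_jU^\pm$ are bounded on $\{\pm y>0\}$ near $\overline{\Omega_0}$. Such a function extends smoothly.
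\end{proof}

\subsection{Coefficients on discs}
From now on $\eps$ runs through a sequence tending to zero. All objects may depend on $\eps$, but constants may not. We write $O(\eps^\infty)$ for a quantity that is $O(\eps^m)$ for every $m$.

Let $\pi(\zeta)\in\overline{\Omega_0}$ and $y(\zeta)=O(\eps)$, and fix a sign $\pm$. Let $P:\CC\to\CC^{n+1}$ be a polynomial of bounded degree. Let $D\subset\CC$ be a closed disc that stays in a bounded set and has radius bounded below. We call $P$ \emph{admissible on $D$} if
\[
|P|\le\eps^{1/2}\quad\text{and}\quad\pm y(E_\zeta\circ P)\ge\eps^2\qquad\text{on }D.
\]
If $P$ is admissible on the unit disc, we set
\[
F^\pm(\zeta,P,k):=\frac1{2\pi}\int_0^{2\pi}U^\pm\big(E_\zeta(P(e^{i\theta}))\big)\,e^{-ik\theta}\,d\theta .
\]

\begin{lemma}\label{lem:discs}
Let $k\to\infty$ with $k=O(|\log\eps|)$.
\begin{enumerate}[label=(\alph*)]
\item Let $P$ be admissible on $D$ and let $m$ be fixed. There is a holomorphic function $h$ on $D$, with $|h|\le C\eps^{-N}$, whose $k$-th Fourier coefficient on any circle in $D$ differs from that of $U^\pm\circ E_\zeta\circ P$ by $O(\eps^m)$. The function $h$ does not depend on $k$.
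\item If $P$ is admissible on $\{|s|\le r\}$ with $r\ge1$, then $|F^\pm(\zeta,P,k)|\le C\eps^{-N}r^{-k}$.
\item Let $P_\sigma=P+\sigma_1Q_1+\sigma_2Q_2$, where the polynomials $Q_i$ have bounded degree and bounded coefficients. Assume that $P_\sigma$ is admissible on the unit disc for $|\sigma_1|,|\sigma_2|\le2r$, where $r\le\eps^{-1}$. Then, for $|\sigma_1|,|\sigma_2|\le r$, the function $\sigma\mapsto F^\pm(\zeta,P_\sigma,k)$ is holomorphic up to an error $O(\eps^\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $m$, and consider the points $\eta$ with $|\eta|\le\eps^{1/2}$ and $\pm y(E_\zeta(\eta))\ge\eps^2$. By \eqref{eq:dbar}, \eqref{eq:growth} and Lemma~\ref{lem:smooth}, at these points $\partial_{\bar\eta_i}(U^\pm\circ E_\zeta)$ is the sum of a uniformly smooth function and an error $O(\eps^\infty)$. By Taylor's formula at $\eta=0$,
\begin{equation}\label{eq:poly}
\partial_{\bar\eta_i}(U^\pm\circ E_\zeta)=R_i(\eta,\bar\eta)+O(\eps^m),
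\end{equation}
where $R_i$ is a polynomial of degree at most $2m$ with bounded coefficients.

Compose \eqref{eq:poly} with $P$. Integrate the polynomial part in $\bar s$, and apply the Cauchy--Pompeiu formula on $D$ to the error. This gives
\[
U^\pm\circ E_\zeta\circ P=h+S+O(\eps^m),
\]
where $h$ is holomorphic and $S$ is a polynomial in $(s,\bar s)$ of bounded degree, with bounded coefficients. Since $k\to\infty$, the $k$-th Fourier coefficient of $S$ on any circle is eventually zero. This proves (a). Part (b) follows from Cauchy's estimate with $m$ large, because $r^{-k}$ is bounded below by a power of $\eps$.

For (c), differentiate under the integral sign and use \eqref{eq:poly}. The polynomial part again has no $k$-th Fourier coefficient, so $\partial_{\bar\sigma_i}F^\pm=O(\eps^\infty)$. Applying the Cauchy--Pompeiu formula in each variable shows that $F^\pm$ differs by $O(\eps^\infty)$ from its Cauchy integral over $\{|\sigma_1|=|\sigma_2|=2r\}$.
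\end{proof}

\section{Structure of CR measures in hypersurface type}\label{sec:main}

We keep the notation of Sections~\ref{sec:prelim} and~\ref{sec:cauchy}. For $c=(c_0,\dots,c_m)$ with $c_l\in\CC^{n+1}$, put
\[
P_c(s):=\eps c_0+\sum_{l=1}^mc_l(\eps s)^l .
\]

\begin{definition}[Resonant points]\label{def:res}
A point $p\in\Omega_0$ is \emph{resonant} if there are a constant $B\ge1$ and a sequence $\eps\to0$ along which one can find points $\zeta\to p$, tuples $c^\pm$ and integers $k^\pm$ such that, for \emph{both} signs,
\begin{enumerate}[label=(R\arabic*)]
\item $|y(\zeta)|\le B\eps$, $\deg P_{c^\pm}\le B$, $|c_l^\pm|\le B$ and $B^{-1}\le k^\pm/|\log\eps|\le B$;
\item $\pm y(E_\zeta(P_{c^\pm}(s)))\ge\eps/B$ for $|s|\le1$;
\item $|F^\pm(\zeta,P_{c^\pm},k^\pm)|\ge\eps^B$.
\end{enumerate}
We denote by $\Sigma$ the closure in $\Omega_0$ of the set of resonant points.
\end{definition}

\subsection{Tools}
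The first tool is a criterion for absolute continuity on the line. Let $\hat\phi$ be smooth, real and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $j\ge1$ define $\psi_j^\pm$ by
\[
\widehat{\psi_j^\pm}(\tau):=\big(\hat\phi(2^{-j}\tau)-\hat\phi(2^{1-j}\tau)\big)\mathbf 1_{\{\pm\tau>0\}} .
\]
Thus $\psi_j^-=\overline{\psi_j^+}$. For a finite measure $\nu$ on $\RR$ and a smooth function $g$ that is bounded together with its derivative, we have
\begin{equation}\label{eq:comm}
\|\psi_j^\pm*(g\nu)-g\,(\psi_j^\pm*\nu)\|_{L^1}\le C2^{-j}\|g'\|_\infty\|\nu\| .
\end{equation}

\begin{theorem}\label{thm:line}
Let $\nu$ be a finite complex measure on $\RR$ such that
\[
\sum_{j\ge1}\int_\RR\min\big(|\psi_j^+*\nu|,|\psi_j^-*\nu|\big)\,dt<\infty .
\]
Then $\nu$ is absolutely continuous.
\end{theorem}

Theorem~\ref{thm:line} is proved in Appendix~\ref{app:line}. The second tool straightens the discs in Definition~\ref{def:res} and raises the order of the coefficients. What matters is that $B_1$ does not depend on $R$.

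\begin{lemma}\label{lem:normal}
Let $p$ be resonant. There is a constant $B_1$ such that, for every large $R$, one can find $\eps\to0$, $\zeta\to p$, $c^\pm$ and $k^\pm$ with $|y(\zeta)|\le\eps/2$, $\deg P_{c^\pm}\le B_1$ and
\begin{gather*}
|c_0^\pm\mp ie|\le B_1/R,\qquad c_1^\pm\to e/4,\qquad c_l^\pm\to0\quad(l\ge2),\\
R/B_1\le k^\pm/|\log\eps|\le B_1R,\qquad |F^\pm(\zeta,P_{c^\pm},k^\pm)|\ge\eps^{B_1}4^{-k^\pm}.
\end{gather*}
\end{lemma}

\begin{proof}
Start from the data of Definition~\ref{def:res}. We keep $\zeta$ and replace $\eps$ by $R\eps$. The two signs are treated in the same way, so we take the sign $+$ and drop it from the notation. After a rotation of $s$ we have $c_1=ae+c_1'$ with $a\ge0$ and $\ell_\zeta(c_1')=0$. By \eqref{eq:height}, for bounded $s$,
\begin{equation}\label{eq:ab}
y(E_\zeta(P_c(s)))=\eps\,(b+a\Im s+o(1)),
\end{equation}
where $a,b\le B'$ and $B'$ depends only on $B$ and on the charts. By (R2), $b-a\ge1/B-o(1)$. Moreover, $a$ is bounded below. Indeed, if $a\le a_0$, then $P_c$ is admissible on $\{|s|\le1/(2Ba_0)\}$, and for small $a_0$ Lemma~\ref{lem:discs}(b) contradicts (R3).

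\emph{Step 1: Straightening.} Consider
\[
P_\sigma(s):=\eps c_0+\eps(ae+\sigma c_1')s+\sigma\sum_{l\ge2}c_l(\eps s)^l,\qquad|\sigma|\le2\eps^{-1/4}.
\]
For bounded $s$ we have $P_\sigma=O(\eps^{3/4})$ and $\ell_\zeta(P_\sigma-P_c)=O(\eps^{7/4})$. Hence \eqref{eq:ab} holds for $P_\sigma$ too. By Lemma~\ref{lem:discs}(c), $F(\zeta,P_\sigma,k)$ is holomorphic in $\sigma$ up to $O(\eps^\infty)$. It is $O(\eps^{-N})$, and its modulus at $\sigma=1$ is at least $\eps^B$. The three-circles theorem with radii $\eps^{1/4},1,\eps^{-1/4}$ gives a value $\sigma$ such that
\begin{equation}\label{eq:three}
|\sigma|=\eps^{1/4},\qquad|F(\zeta,P_\sigma,k)|\ge\eps^{B''},\qquad B'':=2B+N+1.
\end{equation}

\emph{Step 2: Re-expansion.} Use the variable $z=as$, and put $z_0:=i(R-b)$ and $R_1:=R-1/(2B)$. By \eqref{eq:ab}, $P_\sigma$ is admissible on $\{|z-z_0|\le R_1\}$. For large $R$ and small $\eps$ we have $|z_0|+a\le R-3/(4B)$, so this disc contains the circle $\{|z|=a\}$. Let
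\[
h(z)=\sum_l\beta_l\Big(\frac{z-z_0}R\Big)^l,\qquad|\beta_l|\le C\eps^{-N}\Big(\frac R{R_1}\Big)^l,
\]
be the function of Lemma~\ref{lem:discs}(a), with $m$ large in terms of $B$ and $R$. By \eqref{eq:three},
\begin{equation}\label{eq:binom}
\frac{\eps^{B''}}2\le\sum_{l\ge k}|\beta_l|\,\omega_l,\qquad
\omega_l:=\binom lk\Big(\frac{|z_0|}R\Big)^{l-k}\Big(\frac aR\Big)^k\le\Big(\frac{|z_0|+a}R\Big)^l\le1.
\end{equation}
Let $A\ge1$. Each term is at most $C\eps^{-N}\exp(-l/(4BR))$, so the terms with $l>AR|\log\eps|$ add up to $O(\eps^{A/(4B)-N})$. If $l<R|\log\eps|/A$, then $|\beta_l|\le C\eps^{-N-1}$ and
\[
\omega_l\le\Big(\frac{3la}{kR}\Big)^k\le\Big(\frac{3BB'}A\Big)^k .
\]
Since $k\ge|\log\eps|/B$, we can fix $A$, independently of $R$, so that both ranges contribute $o(\eps^{B''})$ to \eqref{eq:binom}. Hence there is an index $l$ with
\[
R|\log\eps|/A\le l\le AR|\log\eps|,\qquad|\beta_l|\ge\eps^{B''+1}.
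\]
Reparametrize $P_\sigma$ by $z=z_0+Rs/4$. The $l$-th Fourier coefficient on the new unit circle is $\beta_l4^{-l}+O(\eps^m)$. At the new scale $R\eps$, the coefficients of the reparametrized polynomial are
\[
\frac{c_0+z_0e}R+o(1),\qquad\frac e4+o(1),\qquad o(1),\ \dots,\ o(1).
\]
Taking $l$ as the new value of $k$ proves the lemma.
\end{proof}

\subsection{Pseudoconcavity of the resonant set}

\begin{proposition}\label{prop:concave}
Let $p\in\Sigma$. Let $\varphi(\zeta)$ be a smooth real function such that $\varphi(p)=0$ and $\varphi\le0$ on $\Sigma$ near $p$. Then $\Levi_p\varphi$ has at most one positive eigenvalue.
\end{proposition}

\begin{proof}
Suppose that $\Levi_p\varphi$ is positive definite on a complex two-plane $\Pi$. We maximize a functional over pairs of discs, and then increase it by translating both discs in a direction of $\Pi$.

\emph{Step 1: Translating a disc.} For small $\xi\in\CC^{n+1}$ set
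\[
\zeta(\xi):=E_\zeta(\xi),\qquad T_\xi(\eta):=E_{\zeta(\xi)}^{-1}\big(E_\zeta(\xi+\eta)\big).
\]
Then $T_\xi(0)=0$ and $T_0=\mathrm{id}$. Given $c=(c_0,\dots,c_m)$, define $c(\xi)$ by
\[
c_0(\xi):=\frac{T_\xi(\eps c_0)}\eps,\qquad
c_l(\xi):=\frac1{l!}\,\partial_s^l\Big|_{s=0}T_\xi(\eps c_0+c_1s+\dots+c_ms^m).
\]
Thus $c(0)=c$. Let $|y(\zeta)|,|\xi|\le\eps$. By \eqref{eq:dbar} and Lemma~\ref{lem:charts}(a), $\bar\partial T_\xi$ and all its derivatives are $O(\eps^\infty)$ for $\eta=O(\eps)$. For bounded $c$, Taylor's formula therefore gives
\begin{equation}\label{eq:translate}
E_{\zeta(\xi)}\big(P_{c(\xi)}(s)\big)=E_\zeta\big(\xi+P_c(s)\big)+O(\eps^{m+1}),\qquad|s|\le1.
\end{equation}

We need a penalization of $c$ whose derivatives are bounded independently of $m$. For $l\ge1$, the chain rule gives
\begin{equation}\label{eq:triangular}
c_l(\xi)=\partial T_\xi(\eps c_0)\,c_l+Q_l(\xi,\zeta,\eps c_0,c_1,\dots,c_{l-1}),
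\end{equation}
where $Q_1=0$ and the smooth functions $Q_l$ do not depend on $m$. Choose $\kappa_2,\kappa_3,\ldots>0$ successively, so that the $\xi$-derivatives of $\kappa_lQ_l$ of order at most two are bounded by $2^{-l}$ whenever $|c_0|,|c_1|\le2$ and $\kappa_i|c_i|\le1$ for $2\le i<l$. For a pair $c=(c^+,c^-)$ put
\begin{gather*}
\mathcal N(c):=\sum_\pm\Big(|c_0^\pm\mp ie|^2+|c_1^\pm-e/4|^2+\sum_{l=2}^m\kappa_l^2|c_l^\pm|^2\Big),\\
g^\pm:=\pm\Im\ell_\zeta(c_0^\pm),\qquad a^\pm:=|\ell_\zeta(c_1^\pm)|.
\end{gather*}
Fix $\vartheta\in(0,1)$ such that $\mathcal N(c)\le\vartheta$ implies $g^\pm\in[0.9,1.1]$ and $a^\pm\in[0.2,0.3]$. Define
\[
\Gamma^\pm(\zeta,c):=\log(g^\pm/a^\pm)-\mathcal N(c)-|\zeta-p|^2+\Lambda\varphi(\zeta),
\]
where $\Lambda>0$ is a constant. Evaluate $\Gamma^\pm$ at $(\zeta(\xi),c(\xi))$, with $\mathcal N(c)\le\vartheta$. By \eqref{eq:triangular} and the choice of the $\kappa_l$, the second $\xi$-derivatives at $\xi=0$ of the first three terms are bounded independently of $m$ and $\eps$. We can therefore fix $\Lambda$ large and $\delta$ small, independently of $m$, so that for $|\zeta-p|\le\delta$ and $\xi\in\Pi$,
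\begin{equation}\label{eq:Gamma}
\Gamma^\pm(\zeta(\xi),c(\xi))\ge\Gamma^\pm(\zeta,c)+\Re q^\pm(\xi)+|\xi|^2-C_m|\xi|^3.
\end{equation}
Here $q^\pm$ is a holomorphic polynomial of degree at most two with $q^\pm(0)=0$. We also require that the closed $\delta$-ball about $p$ projects into $\Omega_0$, and that $\varphi\le0$ on the part of $\Sigma$ in this ball.

\emph{Step 2: The functional.} Put $\delta_1:=\frac1{10}\min(\vartheta,\delta^2,\frac1{10})$. Choose a resonant point $p'$ with
\[
|p'-p|<\delta/2,\qquad\Lambda\varphi(p')-|p'-p|^2>-\delta_1 .
\]
Apply Lemma~\ref{lem:normal} at $p'$, and keep the resulting $\eps$ and $k^\pm$. For an integer $m\ge B_1$, consider the compact set
\[
\mathcal K:=\{(\zeta,c):\ |\zeta-p|\le\delta,\ |y(\zeta)|\le\eps/2,\ \mathcal N(c)\le\vartheta\}.
\]
By \eqref{eq:height}, on $\mathcal K$ and for bounded $s$,
\begin{equation}\label{eq:heightK}
\pm y(E_\zeta(P_{c^\pm}(s)))\ge\eps g^\pm\pm y(\zeta)-\eps a^\pm|s|-O(\eps^2).
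\end{equation}
This is at least $\eps/20$ for $|s|\le1$. Hence we may define the upper semicontinuous function
\[
W(\zeta,c):=\min_\pm\Big(\frac1{k^\pm}\log|F^\pm(\zeta,P_{c^\pm},k^\pm)|+\Gamma^\pm(\zeta,c)\Big).
\]
For large $R$, the data given by Lemma~\ref{lem:normal} eventually lie in $\mathcal K$. They satisfy
\begin{gather*}
\frac1{k^\pm}\log|F^\pm|\ge-\log4-\frac{B_1^2}R,\\
\log\frac{g^\pm}{a^\pm}-\mathcal N(c)=\log4+O(1/R)+o(1).
\end{gather*}
Fix $R$, independently of $m$, so large that $NB_1/R\le\delta_1/2$ and that, for small $\eps$,
\begin{equation}\label{eq:lower}
\max_{\mathcal K}W\ge-2\delta_1 .
\end{equation}
The functions $\Gamma^\pm$ are bounded above independently of $m$, and $k^\pm\le B_1R|\log\eps|$. So there is an integer $B_2\ge B_1$, independent of $m$, such that
\begin{equation}\label{eq:alive}
W(\zeta,c)\ge-2\delta_1\quad\Longrightarrow\quad|F^\pm(\zeta,P_{c^\pm},k^\pm)|\ge\eps^{B_2}\text{ for both signs.}
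\end{equation}
We now fix $m:=4(B_2+N+1)$ and put $\rho:=\eps^{B_2+N+1}$.

\emph{Step 3: The maximum is interior.} Let $(\zeta,c)$ maximize $W$ on $\mathcal K$, and pass to a subsequence along which $\zeta$ converges. By \eqref{eq:heightK}, \eqref{eq:lower} and \eqref{eq:alive}, the limit is a resonant point. Therefore $\varphi(\zeta)\le o(1)$.

By \eqref{eq:heightK}, $P_{c^\pm}$ is admissible on the disc of radius $(g^\pm\pm y(\zeta)/\eps)/a^\pm-\eps^{1/2}$. Lemma~\ref{lem:discs}(b) gives
\[
\frac1{k^\pm}\log|F^\pm|+\log\frac{g^\pm}{a^\pm}
\le\frac{NB_1}R-\log\Big(1\pm\frac{y(\zeta)}{\eps g^\pm}\Big)+o(1).
\]
We use this for a sign with $\pm y(\zeta)\ge0$. Together with \eqref{eq:lower}, it yields
\[
\frac{|y(\zeta)|}{2\eps}+\mathcal N(c)+|\zeta-p|^2\le3\delta_1
\]
for small $\eps$. In particular, $(\zeta(\xi),c(\xi))\in\mathcal K$ whenever $|\xi|\le\rho$.

\emph{Step 4: Increasing both terms at once.} Put
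\[
F_\xi^\pm:=F^\pm(\zeta,\xi+P_{c^\pm},k^\pm),\qquad\xi\in\Pi .
\]
By Lemma~\ref{lem:discs}(c), there are holomorphic functions $f^\pm$ on $\{\xi\in\Pi:|\xi|<2\rho\}$ such that $f^\pm(\xi)=F_\xi^\pm+O(\eps^\infty)$. By \eqref{eq:growth}, $F_\xi^\pm-F_0^\pm=O(\eps^{B_2+1})$ on this ball, while $|F^\pm_0|\ge\eps^{B_2}$. Thus $f^\pm$ has a holomorphic logarithm. By \eqref{eq:translate}, \eqref{eq:growth} and the choice of $m$,
\begin{equation}\label{eq:relative}
F^\pm\big(\zeta(\xi),P_{c^\pm(\xi)},k^\pm\big)=f^\pm(\xi)\,\big(1+O(\rho^3)\big).
\end{equation}
Consider the holomorphic functions
\[
h^\pm(\xi):=\frac1{k^\pm}\log\frac{f^\pm(\xi)}{f^\pm(0)}+q^\pm(\xi),\qquad h^\pm(0)=0.
\]
Since $\Pi$ has complex dimension two, the analytic set $\{h^+=h^-\}$ has positive dimension at $0$. By the maximum principle on analytic sets, it contains a point $\xi$ with $|\xi|=\rho$ and $\Re h^+(\xi)=\Re h^-(\xi)\ge0$. At this point, \eqref{eq:Gamma} and \eqref{eq:relative} show that each of the two terms in the definition of $W$ has increased by at least $\rho^2-O(\rho^3)$. For small $\eps$, this contradicts the maximality of $(\zeta,c)$.
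\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a point of an open orbit, and pull $\mu$ back to the box of Lemma~\ref{lem:box}. Choose $\Omega_0$ so that it contains the segment of that lemma. We must show that $\mu$ is absolutely continuous near $0$.

\emph{Step 1: The origin is not in $\Sigma$.} Let $p\in\Sigma$. The Levi form vanishes at $p$. Otherwise, for one choice of sign, $\pm\Levi_py$ would be positive on some vector of $\ker\ell_p$. The function $\varphi=\pm y+\Lambda y^2$ vanishes on $\Sigma$, and
\[
\Levi_p\varphi=\pm\Levi_py+\tfrac\Lambda2|\ell_p|^2
\]
would have two positive eigenvalues for large $\Lambda$. This contradicts Proposition~\ref{prop:concave}.

Next, let $\psi(x,t)$ be smooth and real, with $\psi(p)=0$ and $\psi\le0$ on $\Sigma$ near $p$. We claim that $d\psi$ annihilates $H_p$. If not, the complex linear forms $\ell':=\partial(\psi\circ E_p)(0)$ and $\ell_p$ are independent. The function $\varphi=\psi+\Lambda(\psi^2+y^2)$ is nonpositive on $\Sigma$ near $p$, and
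\[
\Levi_p\varphi=\Levi_p\psi+2\Lambda|\ell'|^2+\tfrac\Lambda2|\ell_p|^2 .
\]
For large $\Lambda$, this again contradicts Proposition~\ref{prop:concave}.

By Theorem~\ref{thm:bony}, $\Sigma$ is invariant under the flows of sections of $H$ in $\Omega_0$. The segment of Lemma~\ref{lem:box} is an integral curve of such a section, and it ends outside $\Sigma$. Hence $0\notin\Sigma$. Choose an open box $V\times I\ni0$ whose closure lies in $\Omega_0\setminus\Sigma$.

\emph{Step 2: Restriction to lines.} For $y>0$, the function
\[
u_y(x,t):=U^+(x,t+iy)+U^-(x,t-iy)
\]
is the Poisson integral of $f$ in the variable $t$. Hence $\|u_y\|_{L^1}\le\|f\|$. For each $x$, the norm $\|u_y(x,\cdot)\|_{L^1}$ increases as $y\downarrow0$. By monotone convergence, $f(x,\cdot)$ is a finite measure for almost every $x$, and $\int\|f(x,\cdot)\|\,dx\le\|f\|$. It therefore suffices to fix such an $x\in V$ and to prove that $\nu:=f(x,\cdot)$ is absolutely continuous on $I$.

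\emph{Step 3: Summability.} Let $K$ be a large constant. For $j\ge1$ put $\eps:=Kj2^{-j}$ and $\mathcal J:=\mathbb Z\cap[Kj/4,4Kj]$, and define
\[
A_l^\pm(t):=\frac{\eps^l}{l!}\,\partial_w^lU^\pm(x,t\pm i\eps),\qquad
G_j^\pm:=\sum_{l\in\mathcal J}(\pm i)^{-l}A_l^\pm .
\]
The first formula in \eqref{eq:U} gives $\|A_l^\pm\|_{L^1}\le\|\nu\|$ for $l\ge1$, so $\|G_j^\pm\|_{L^1}\le Cj$. The second gives
\[
\widehat{G_j^\pm}(\tau)=\mathbf 1_{\{\pm\tau>0\}}\,\hat\nu(\tau)\sum_{l\in\mathcal J}e^{-\eps|\tau|}\frac{(\eps|\tau|)^l}{l!}.
\]
On the spectrum of $\psi_j^\pm$ we have $Kj/2\le\eps|\tau|\le2Kj$. By the tail bounds for the Poisson distribution, the last sum is then $1+O(e^{-cKj})$, with an absolute constant $c>0$. We fix $K$ so large that
\begin{equation}\label{eq:approx}
\|\psi_j^\pm*\nu-\psi_j^\pm*G_j^\pm\|_\infty\le C2^{-j}.
\end{equation}

We claim that, for all large $j$ and every $t\in I$, there is a sign such that
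\begin{equation}\label{eq:dead}
|A_l^\pm(t')|\le\eps^2\qquad\text{for all }l\in\mathcal J\text{ and }|t'-t|\le\eps .
\end{equation}
Suppose not. Then for infinitely many $j$ there are $t\in I$, points $t^\pm$ with $|t^\pm-t|\le\eps$, and indices $k^\pm\in\mathcal J$ with $|A^\pm_{k^\pm}(t^\pm)|>\eps^2$. Take $\zeta=(x,t)$ and $P^\pm(s)=(t^\pm-t\pm i\eps+\eps s/2)e$. Then
\[
F^\pm(\zeta,P^\pm,k^\pm)=2^{-k^\pm}A^\pm_{k^\pm}(t^\pm).
\]
As $|\log\eps|$ is comparable to $j$, conditions (R1)--(R3) hold for some $B$. So any limit point of the points $\zeta$ is resonant, against the choice of $V\times I$. This proves the claim.

By \eqref{eq:approx} and \eqref{eq:dead}, on $I$ and for large $j$,
\[
\min_\pm|\psi_j^\pm*\nu|\le C2^{-j}+Cj\eps^2+\sum_\pm\big(|\psi_j^\pm|\mathbf 1_{\{|\cdot|>\eps\}}\big)*|G_j^\pm| .
\]
Since $2^j\eps=Kj$, the rapid decay of the kernels gives $\int_{|t|>\eps}|\psi_j^\pm|\le Cj^{-3}$. Hence
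\[
\int_I\min_\pm|\psi_j^\pm*\nu|\,dt\le Cj^{-2}.
\]
By \eqref{eq:comm}, the measure $g\nu$ satisfies the hypothesis of Theorem~\ref{thm:line} for every $g\in C_c^\infty(I)$. Thus $\nu$ is absolutely continuous on $I$.
\end{proof}

\section{Singular CR measures in higher codimension}\label{sec:example}

On the unit sphere $S^3\subset\CC^2$, with its normalized measure, consider the standard CR vector field
\[
L_0=z_2\partial_{\bar z_1}-z_1\partial_{\bar z_2}=X_0+iY_0 .
\]
It annihilates holomorphic functions, and $X_0,Y_0,[X_0,Y_0]$ form a frame. We write $r:=|z_1|^2$.

\subsection{A solution with nowhere dense support}

\begin{lemma}\label{lem:torus}
For every large integer $\lambda$ there are $G,c_\lambda\in C^\infty(S^3)$ such that $L_0G=c_\lambda G$ and
\[
G=0\ \text{ for }r\le0.45,\qquad G=1\ \text{ for }r\ge0.6,\qquad|G|\le e^{3\lambda}.
\]
Moreover, $\|c_\lambda\|_{C^k}=O(\lambda^{-m})$ for all $k$ and $m$.
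\end{lemma}

\begin{proof}
For $j\ge1$ put
\[
w_j:=2^{-j}/10,\qquad r_j:=0.45+2w_j,\qquad r_j^*:=r_j-w_j/3,\qquad N_j:=60\lambda8^j .
\]
Then $r_j-r_{j+1}=w_j$, the number $m_j:=N_jr_j^*$ is an integer, and $N_jw_j^2=0.6\,\lambda2^j$. Let
\[
u_0:=1,\qquad u_j:=a_jz_1^{m_j}z_2^{N_j-m_j}.
\]
On the sphere, $\varphi_j:=\log|u_j|$ depends only on $r$. We choose the constants $a_j>0$ successively so that $\varphi_j(r_j)=\varphi_{j-1}(r_j)$. For $j\ge1$,
\[
\varphi_j'(r)=\frac{N_j(r_j^*-r)}{2r(1-r)},\qquad\text{and}\qquad2\le\frac1{2r(1-r)}\le2.04\quad\text{on }[0.45,0.5625].
\]
Let $M_j:=\max\varphi_j=\varphi_j(r_j^*)$. Then $M_1\le\lambda$. Comparing $M_j$ and $M_{j+1}$ with the common value at $r_{j+1}$, we find
\[
M_{j+1}-M_j\le\frac{1.02}9N_{j+1}w_{j+1}^2-\frac49N_jw_j^2\le-\frac{\lambda2^j}{10}.
\]
Therefore
\begin{equation}\label{eq:decay}
|u_j|\le\exp\big(\lambda(2-2^j/10)\big).
\end{equation}

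The intervals $I_j:=\{|r-r_j|\le w_j/4\}$ are disjoint. On $I_j$ we have $\varphi_{j-1}'\ge0$ and $\varphi_j'\le-N_jw_j/6$. Consequently,
\begin{equation}\label{eq:ratio}
\begin{aligned}
|u_j/u_{j-1}|&\le e^{-\lambda2^j/80}&&\text{for }w_j/8\le r-r_j\le w_j/4,\\
|u_{j-1}/u_j|&\le e^{-\lambda2^j/80}&&\text{for }w_j/8\le r_j-r\le w_j/4.
\end{aligned}
\end{equation}
For $j\ge1$ choose a cutoff $0\le\chi_j(r)\le1$ with $|\chi_j^{(k)}|\le C_k2^{jk}$, equal to $1$ on the first of the intervals
\[
\Big[r_{j+1}-\frac{w_{j+1}}8,\ r_j+\frac{w_j}8\Big]\subset\Big[r_{j+1}-\frac{w_{j+1}}4,\ r_j+\frac{w_j}4\Big]
\]
and supported in the second. Choose $\chi_0$ in the same way, with both right endpoints replaced by $1$. Set
\[
G:=\sum_{j\ge0}\chi_j(r)\,u_j .
\]
At most two terms are nonzero at each point. For $0.45\le r\le0.6$, a derivative of order $k$ of $u_j$, or of a ratio in \eqref{eq:ratio}, is at most $C_kN_j^k$ times its modulus. By \eqref{eq:decay}, $G$ is smooth, and it has the stated values and bound.

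We have $L_0G=0$ outside the regions in \eqref{eq:ratio}, and we put $c_\lambda=0$ there. In each of those regions $G=u(1+\chi v)$. Here $u$ is the larger monomial, $v$ is the small ratio, and $\chi$ is the cutoff of the smaller monomial. We put
\[
c_\lambda:=\frac{(L_0\chi)\,v}{1+\chi v}.
\]
Its derivatives of order $k$ on $I_j$ are at most $C_k(\lambda8^j)^{k+1}e^{-\lambda2^j/80}$. Hence $c_\lambda$ is smooth and satisfies the stated estimates.
\end{proof}

\begin{lemma}\label{lem:hole}
Let $p\in S^3$, $k\in\mathbb N$ and $\delta>0$. There are $g,c\in C^\infty(S^3)$ such that
\[
L_0g=cg,\qquad\|c\|_{C^k}<\delta,\qquad|g|\le1,\qquad\|g-1\|_{L^1}<\delta,
\]
and $g$ vanishes on a nonempty open subset of the $\delta$-ball about $p$.
\end{lemma}

\begin{proof}
By the action of $SU(2)$, which preserves $L_0$, we may assume that $p=(-1,0)$. Let $\rho:=\lambda^{-4}$ and $a:=1-\rho$, and consider the CR automorphism
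\[
\Phi(z):=\Big(\frac{z_1+a}{1+az_1},\ \frac{\sqrt{1-a^2}\,z_2}{1+az_1}\Big).
\]
We have $L_0(G\circ\Phi)=\kappa\,(L_0G)\circ\Phi$ for a smooth function $\kappa$. Since $|1+az_1|\ge\rho$, each $C^k$ norm of $\Phi$ and of $\kappa$ is bounded by a power of $\lambda$. Thus $c:=\kappa\,(c_\lambda\circ\Phi)$ tends to $0$ in $C^k$ as $\lambda\to\infty$.

Let $D:=\{|\Phi_1|^2\le0.6\}$, so that $G\circ\Phi=1$ outside $D$. On $D$,
\[
\frac15\le|1-\Phi_1|=\frac{\rho\,|1-z_1|}{|1+az_1|},\qquad\text{hence}\qquad|1+z_1|\le11\rho .
\]
In particular, $D$ shrinks to $p$. The function
\[
\Psi(z):=\exp\Big(-15\lambda\rho^{1/2}(1+\rho+z_1)^{-1/2}\Big)
\]
is holomorphic near the closed unit ball, and $|\Psi|\le1$ on $S^3$. On $D$ we have $\Re(1+\rho+z_1)^{-1/2}\ge(24\rho)^{-1/2}$, so $|\Psi|\le e^{-3\lambda}$ there. Since $\lambda\rho^{1/2}\to0$, we also have $\Psi\to1$ pointwise on $S^3\setminus\{p\}$. For large $\lambda$, the function $g:=\Psi\cdot(G\circ\Phi)$ has all the required properties.
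\end{proof}

\begin{proposition}\label{prop:cheese}
There are $c\in C^\infty(S^3)$ and a nonzero $u\in L^\infty(S^3)$ such that $L_0u=cu$ in the sense of distributions and $u$ vanishes on a dense open set $O$.
\end{proposition}

\begin{proof}
Let $(p_j)_{j\ge1}$ be dense in $S^3$. Apply Lemma~\ref{lem:hole} at $p_j$, with $k=j$ and $\delta=2^{-j-1}$, to obtain $g_j$ and $c_j$. The series $c:=\sum c_j$ converges in $C^\infty$. The products $g_1\cdots g_J$ are bounded by $1$, and they converge in $L^1$ to a function $u$ with $\|u-1\|_{L^1}\le1/2$. Passing to the limit in
\[
L_0(g_1\cdots g_J)=(c_1+\dots+c_J)\,g_1\cdots g_J
\]
gives $L_0u=cu$. Finally, $u$ vanishes on each of the open sets given by Lemma~\ref{lem:hole}, and their union is dense.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
It suffices to treat $n=1$. The general case follows by taking the product with $\CC^{n-1}$ and extending the measure independently of the new variables.

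Let $u$, $c$ and $O$ be as in Proposition~\ref{prop:cheese}. Let $\mathcal F$ be the Fr\'echet space of smooth maps $\beta:S^3\to\CC^{d-1}$ that vanish outside $O$. Each $\beta\in\mathcal F$ defines a CR structure of type $(1,d)$ on $S^3\times\RR^{d-1}$, spanned by
\[
L=X+iY:=L_0+\beta(z)\cdot\partial_s+c(z)\,s_1\partial_{s_1}.
\]
Consider the nonzero measure $\mu:=u(z)\,\delta_0(s_1)$, which is constant in $s_2,\dots,s_{d-1}$. Since $\beta u=0$ and $s_1\delta_0'=-\delta_0$,
\[
L\mu=cu\,\delta_0+\beta_1u\,\delta_0'-cu\,\delta_0=0 .
\]
This proves (b) for every $\beta\in\mathcal F$. It remains to choose $\beta$ so that (a) holds.

Fix $z\in O$. The fields $X$, $Y$ and $[X,Y]$ project to a frame of $S^3$. Subtracting a combination of them from $(\operatorname{ad}X)^{j+1}Y$, for $j=1,\dots,d$, leaves a vertical field. Over $z$ it has the form
\[
(A_j+s_1B_je_1)\cdot\partial_s,\qquad A_j\in\RR^{d-1},\quad B_j\in\RR,
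\]
where $e_1$ is the first basis vector and $B_j$ does not depend on $\beta$. The tuple $A=(A_1,\dots,A_d)$ is continuous in $\beta$. For fixed $\Re\beta$, it is an affine function of $\Im\beta$. This affine function is onto. Indeed, add to $\Im\beta$ a map $b$ supported in $O$ with $b(z')=O(|z'-z|^{j+1})$. This leaves $A_1,\dots,A_{j-1}$ unchanged and adds the arbitrary vector $X_0^{j+1}b(z)$ to $A_j$.

The $(d-1)\times d$ matrices of rank less than $d-1$ form an algebraic set of codimension two. Hence the tuples $A$ for which the vectors $A_j+s_1B_je_1$ fail to span $\RR^{d-1}$ for some $s_1\in\RR$ form a semialgebraic set of positive codimension. This set is nowhere dense. It follows that, for $\beta$ in a dense open subset of $\mathcal F$, the bundle $H$ is bracket-generating at every point of $\{z\}\times\RR^{d-1}$.

By Baire's theorem, we can choose $\beta$ so that this holds for all $z$ in a countable dense subset $O'$ of $O$. Then $H$ is bracket-generating on a dense open set. Finally, consider the orbit of any point in any of its open neighborhoods. Short curves in $S^3$ tangent to $X_0$ and $Y_0$ lift to short curves tangent to $H$. By Chow's theorem, the projection of the orbit to $S^3$ therefore has nonempty interior, and so it meets $O'$. Thus $H$ is bracket-generating at some point of the orbit, and the orbit is open.
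\end{proof}

\appendix
\section{A criterion for absolute continuity on the line}\label{app:line}

In this section we prove Theorem~\ref{thm:line}. Choose $\tilde\psi^\pm$ whose Fourier transforms are smooth, equal to $1$ on $\pm[1/2,2]$ and supported in $\pm[1/4,4]$. Put $\tilde\psi_j^\pm:=2^j\tilde\psi^\pm(2^j\cdot)$. Then
\begin{equation}\label{eq:calderon}
\nu=\phi*\nu+\sum_{j\ge1}\sum_\pm\tilde\psi_j^\pm*\psi_j^\pm*\nu
\end{equation}
in the sense of tempered distributions. Fix a Schwartz function $\omega\ge0$ with $\omega(0)>0$ and $\operatorname{supp}\hat\omega\subset[-1,1]$. For a tempered distribution $v$ set
\[
\omega_J:=2^J\omega(2^J\cdot),\qquad\mathcal Mv:=\sup_{J\ge0}|\omega_J*v| .
\]
On measures, $\mathcal M$ is dominated by the Hardy--Littlewood maximal operator. In particular, $\alpha|\{\mathcal Mh>\alpha\}|\to0$ as $\alpha\to\infty$ for every $h\in L^1$.

\begin{lemma}\label{lem:weak}
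Given measurable sets $S_j^\pm\subset\RR$, define
\[
T\eta:=\sum_{j\ge1}\sum_\pm\tilde\psi_j^\pm*\big(\mathbf 1_{S_j^\pm}\,\psi_j^\pm*\eta\big).
\]
Then $\alpha|\{\mathcal MT\eta>\alpha\}|\le C\|\eta\|$ for all $\alpha>0$ and all finite measures $\eta$. The constant $C$ does not depend on the sets.
\end{lemma}

\begin{proof}
By Plancherel's theorem, $T$ is bounded on $L^2$. Hence $\eta\mapsto(\omega_J*T\eta)_J$ is bounded from $L^2$ to $L^2(\ell^\infty)$. The function $\omega_J*\tilde\psi_j^\pm$ vanishes for $j\ge J+2$. For $j<J+2$, it is an $L^1$-normalized Schwartz bump at scale $2^{-j}$, uniformly in $J$. The kernel $K_J(t,s)$ of $\omega_J*T$ therefore satisfies
\[
|\partial_sK_J(t,s)|\le C\sum_j2^{2j}(1+2^j|t-s|)^{-3}\le C|t-s|^{-2},
\]
uniformly in $J$. An operator that is bounded on $L^2$ and has such a kernel is of weak type $(1,1)$, by the vector-valued Calder\'on--Zygmund theorem~\cite{BCP}. Applied to finitely many $J$ at a time, this proves the estimate for $\eta\in L^1$. For a measure, mollify $\eta$. Each $\omega_J*T\eta$ is the pointwise limit of the corresponding functions for the mollified measures, so Fatou's lemma concludes the proof.
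\end{proof}

\begin{lemma}\label{lem:reverse}
Let $\sigma$ be a finite positive measure with singular part $\sigma^s$. Then
\[
\|\sigma^s\|\le C\limsup_{\alpha\to\infty}\alpha\,|\{\mathcal M\sigma>\alpha\}| .
\]
\end{lemma}

\begin{proof}
At $\sigma^s$-almost every $t$, the ratio $\sigma([t-r,t+r])/r$ tends to infinity as $r\to0$. Let $r_t$ be the largest radius for which this ratio is at least $\alpha$, and put $I_t:=[t-r_t,t+r_t]$. Then $\sigma(I_t)=\alpha r_t$ and $r_t\le\|\sigma\|/\alpha$. Since $\omega$ is nonnegative, and positive near $0$, for large $\alpha$ we have $\mathcal M\sigma>c\alpha$ on $I_t$, where $c>0$ depends only on $\omega$. By the Besicovitch covering theorem, countably many of these intervals, with bounded overlap, cover $\sigma^s$-almost every point. Therefore $\|\sigma^s\|\le C\alpha|\{\mathcal M\sigma>c\alpha\}|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
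Write $\nu=\theta|\nu|$ with $|\theta|=1$. Given $\delta>0$, choose $g\in C_c^\infty(\RR)$ with $|g|\le1$ and $\int|g-\theta|\,d|\nu|<\delta$. The measures
\[
\eta:=\nu-g^2\bar\nu,\qquad\eta':=|\nu|-\bar g\nu
\]
have total variation at most $2\delta$. Since $\psi_j^\pm*\bar\nu=\overline{\psi_j^\mp*\nu}$, estimate \eqref{eq:comm} gives
\begin{equation}\label{eq:reflect}
\psi_j^\pm*\nu=\psi_j^\pm*\eta+g^2\,\overline{\psi_j^\mp*\nu}+\rho_j^\pm,\qquad\|\rho_j^\pm\|_{L^1}\le C_g2^{-j}.
\end{equation}
Let $S_j^\pm:=\{|\psi_j^\pm*\nu|>|\psi_j^\mp*\nu|\}$. Outside $S_j^\pm$, the function $|\psi_j^\pm*\nu|$ is the minimum that appears in the hypothesis. On $S_j^\pm$, the second term on the right of \eqref{eq:reflect} is bounded by that minimum. Hence
\[
\psi_j^\pm*\nu=\mathbf 1_{S_j^\pm}\,\psi_j^\pm*\eta+e_j^\pm,\qquad\sum_j\|e_j^\pm\|_{L^1}<\infty .
\]
Inserting this into \eqref{eq:calderon}, we obtain $\nu=T\eta+h$ with $h\in L^1$.

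The function $|t|\,\omega_J(t)$ is bounded uniformly in $J$, so $|\omega_J*(\bar g\nu)|\le|\omega_J*\nu|+C_g$. It follows that
\[
\mathcal M|\nu|\le\mathcal MT\eta+\mathcal Mh+\mathcal M\eta'+C_g .
\]
By Lemma~\ref{lem:weak} and the weak $(1,1)$ bound for $\mathcal M$,
\[
\limsup_{\alpha\to\infty}\alpha\,|\{\mathcal M|\nu|>\alpha\}|\le C\delta,
\]
where $C$ does not depend on $g$. Since $\delta$ is arbitrary, Lemma~\ref{lem:reverse} shows that $|\nu|$ has no singular part.
\end{proof}

\end{document}
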